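\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\newcommand{\End}{\operatorname{End}^1(M)}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cH{{\mathcal H}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\hx{{\hat x}}
\def\hy{{\hat y}}
\def\hp{{\hat p}}
\def\hq{{\hat q}}
\def\hK{{\hat K}}
\def\hO{{\hat O}}
\def\hd{{\hat d}}

\title{The weak Palis conjecture for endomorphisms}
\author{Claude}
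\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $C^1$ weak Palis conjecture for non-invertible maps in any dimension: every $C^1$ self-map of a closed manifold can be $C^1$ approximated by Morse--Smale maps or by maps with a transverse homoclinic orbit. There is no assumption on the critical set. More precisely, for a $C^1$ generic map, every chain transitive set other than a periodic orbit has transverse homoclinic orbits in each of its neighborhoods. As a corollary, maps with positive entropy contain an open and dense subset of every homotopy class whose action on homology has spectral radius larger than one.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Since the work of Poincar\'e, Birkhoff and Smale, transverse homoclinic orbits have been the standard mechanism for chaos. One such orbit produces a horseshoe, and it survives small perturbations. At the other extreme are the Morse--Smale systems, whose recurrence consists of finitely many hyperbolic periodic orbits. Palis~\cite{Pa} conjectured that these two kinds of systems together are dense. This is known as the \emph{weak Palis conjecture}.

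For diffeomorphisms in the $C^1$ topology, it was proved by Pujals and Sambarino~\cite{PS} on surfaces, by Bonatti, Gan and Wen~\cite{BGW} in dimension three, and by Crovisier~\cite{Cr} in any dimension. Gan and Yang~\cite{GY} proved it for three-dimensional flows, and Xiao and Zheng~\cite{XZ} for flows without singularities. A proof of the strong Palis conjecture for $C^1$ diffeomorphisms has recently been announced in~\cite{YY}.

All these results concern invertible systems. For non-invertible maps, the one-dimensional case follows from Jakobson's theorem~\cite{Ja} on the density of hyperbolicity. In higher dimension there are closing lemmas, due to Wen~\cite{W91} for local diffeomorphisms and to Rovella and Sambarino~\cite{RS} for generic maps. To our knowledge the dichotomy itself has remained open in every dimension larger than one, even for local diffeomorphisms.

The proofs for diffeomorphisms do not carry over. They rely on connecting lemmas, in which one perturbs along the first iterates of a small box and uses that orbits can reach these iterates only through the box. This fails when points have several preimages. They also rely on perturbation results for periodic cocycles whose constants depend on a bound for the inverse of the derivative, and there is no such bound near a critical point. One may lift the map to an embedding in a larger manifold, but perturbations of the lift do not descend.

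In this paper we prove the conjecture for all $C^1$ maps. To state the results, let $M$ be a closed manifold of dimension $d\ge1$, and let $\End$ be the space of all $C^1$ maps $M\to M$ with the $C^1$ topology.

\begin{definition}
An \emph{orbit} of $f\in\End$ is a sequence $(x_n)_{n\in\ZZ}$ with $f(x_n)=x_{n+1}$. A set $\Lambda$ is \emph{invariant} if it is compact, non-empty and $f(\Lambda)=\Lambda$. An \emph{$\varepsilon$-chain} is a sequence $x_0,\dots,x_n$, $n\ge1$, with $d(f(x_i),x_{i+1})<\varepsilon$. An invariant set $\Lambda$ is \emph{chain transitive} if any two of its points are joined by $\varepsilon$-chains in $\Lambda$ for every $\varepsilon>0$. The \emph{chain recurrent set} $\CR(f)$ consists of the points joined to themselves by $\varepsilon$-chains for every $\varepsilon>0$.
\end{definition}

\begin{definition}
A periodic orbit is \emph{hyperbolic} if the derivative at the period is invertible and has no eigenvalue of modulus one. A \emph{connection} from $P$ to $Q$, two hyperbolic periodic orbits, is an orbit $(x_n)$ that is not contained in a periodic orbit and converges to $P$ as $n\to-\infty$ and to $Q$ as $n\to+\infty$. It is \emph{transverse} if for large $n$,
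$$
Df^{2n}\big(T_{x_{-n}}W^u_{loc}(P)\big)+T_{x_n}W^s_{loc}(Q)=T_{x_n}M.
$$
A connection from $P$ to itself is a \emph{homoclinic orbit}.
\end{definition}

Homoclinic orbits of sources, the snap-back repellers of~\cite{Mar}, are included. As in the invertible case, a transverse homoclinic orbit gives a horseshoe: some iterate of the shift on the space of orbits has a subsystem conjugate to the full shift on two symbols~\cite{HL,SW}. In particular, the map has positive entropy and infinitely many periodic points.

Denote by $\cH$ the set of maps with a transverse homoclinic orbit, and by $\cS$ the set of maps whose chain recurrent set is a finite union of hyperbolic periodic orbits. A map is \emph{Morse--Smale} if it belongs to $\cS$ and all its connections are transverse.

\begin{main}\label{m.palis}
The sets $\cS$ and $\cH$ are open and disjoint, and their union is dense in $\End$. Every $C^1$ map of $M$ is a $C^1$ limit of Morse--Smale maps or of maps with a transverse homoclinic orbit.
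\end{main}

Diffeomorphisms and local diffeomorphisms form open subsets of $\End$, so the theorem holds within each class. For diffeomorphisms we obtain a different proof of Crovisier's theorem. Theorem~\ref{m.palis} follows from a local statement:

\begin{main}\label{m.local}
There is a residual set $\cR\subset\End$ with the following property. If $f\in\cR$ and $\Lambda$ is a chain transitive set which is not a periodic orbit, then every neighborhood of $\Lambda$ contains the closure of a transverse homoclinic orbit of $f$.
\end{main}

We draw two consequences for the topological entropy.

\begin{maincor}\label{mc.entropy}
On an open and dense subset of $\End$, a map has zero entropy if and only if it has finitely many periodic points. The interior of the set of zero entropy maps has the same closure as the set of Morse--Smale maps.
\end{maincor}

\begin{maincor}\label{mc.homology}
In every homotopy class whose action on $H_*(M;\RR)$ has spectral radius larger than one, the maps with a transverse homoclinic orbit are $C^1$ open and dense.
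\end{maincor}

The preprint~\cite{OA} constructs a non-invertible $C^1$ map with zero entropy in such a homotopy class, contradicting Shub's entropy conjecture. By Corollary~\ref{mc.homology}, such maps are nowhere dense.

Let us describe the proof. In Section~\ref{s.tower} we observe that the smallest sets to which Theorem~\ref{m.local} applies typically contain a point near which the dynamics is invertible. At such a point we prove a connecting lemma, following Pugh, Hayashi, Arnaud and Bonatti--Crovisier~\cite{Pu,PR,Ha,Ar,BC}. It removes jumps whose size is a \emph{fixed proportion} of the distance to a periodic orbit $O$, and it leaves $O$ unchanged.

Section~\ref{s.minimal} treats an infinite minimal set $K$. If no homoclinic orbit can be created, we show that $K$ is partially hyperbolic with a neutral one-dimensional center. For diffeomorphisms this reduction is due to Wen~\cite{W04} and Crovisier~\cite[Theorem A]{Cr}, building on Liao and Ma\~n\'e; here it has to be done without a bound on $Df^{-1}$.

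The main new argument is in Section~\ref{ss.steering}, and replaces the central models of~\cite{Cr}. We follow a strong stable or unstable plaque along a periodic orbit $O$ close to $K$. At each visit to a fixed ball, we reduce its distance to $O$ by a definite factor. The visits have bounded gaps and the center is neutral, so the distance tends to zero, and the connecting lemma yields a homoclinic orbit.

Section~\ref{s.proofs} deals with sets containing periodic orbits and completes the proofs. The Appendix proves the form of Pugh's linear lemma that we use.

\section{Preliminaries}\label{s.prelim}

We fix a Riemannian metric on $M$. For a linear map $A$, we write $m(A)=\min_{|v|=1}|Av|$.

\subsection{Orbits and hyperbolic sequences}
We use the following elementary facts. The $\alpha$- and $\omega$-limit sets of an orbit are chain transitive. So is any Hausdorff limit of chain transitive sets, or of closed $\varepsilon$-chains with $\varepsilon\to0$. Thus $\CR(f)$ is the union of the chain transitive sets, and it is upper semi-continuous in $f$.

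For an invariant set $\Lambda$, let $\hat\Lambda$ be the compact space of orbits $\hx=(x_n)$ in $\Lambda$, with the metric
$$
\hd(\hx,\hy)=\sup_{n\ge0}2^{-n}d(x_{-n},y_{-n}).
$$
The shift $\sigma$ is a bi-Lipschitz homeomorphism, and it is minimal when $f|_\Lambda$ is minimal. We write $S_n\theta=\sum_{i=0}^{n-1}\theta\circ\sigma^i$. A point of a periodic orbit $O$ is identified with its lift to $\hO$.

\begin{lemma}\label{l.HP}
Let $X_n=E_n\oplus F_n$, $n\in\ZZ$, be finite-dimensional spaces with the maximum norm, and let $0<\lambda<1$. Let $A_n:X_n\to X_{n+1}$ be block diagonal, with $\|A_n|_{E_n}\|\le\lambda$ and $\|(A_n|_{F_n})^{-1}\|\le\lambda$. Let $\varphi_n$ be $\frac{1-\lambda}2$-Lipschitz on the ball of radius $r$, with $|\varphi_n(0)|\le\delta\le\frac{1-\lambda}{2}r$. Then
$$
v_{n+1}=A_nv_n+\varphi_n(v_n),\qquad |v_n|\le r,
$$
has a unique solution on $\ZZ$, and it satisfies $|v_n|\le2\delta/(1-\lambda)$. Any two solutions defined on a half-line of $\ZZ$ are asymptotic along that half-line.
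\end{lemma}

\begin{proof}
The solutions are the fixed points of the operator whose $n$th entry is
$$
\big(A_{n-1}v^E_{n-1}+\varphi^E_{n-1}(v_{n-1}),\ A_n^{-1}(v^F_{n+1}-\varphi_n^F(v_n))\big).
$$
It preserves the ball of radius $r$ and contracts the supremum norm by $\frac{1+\lambda}2$. On a half-line, apply the same estimate to the upper limit of the difference of two solutions.
\end{proof}

In particular, a hyperbolic periodic orbit $P$ has an \emph{isolating neighborhood}: every orbit in it lies in $P$, and every half-orbit in it converges to $P$. The same neighborhood isolates the continuation of $P$ for nearby maps.

We also use Franks' lemma~\cite{Fr}, whose proof by bump functions does not need invertibility. Let $X$ be finite, and let $B_x:T_xM\to T_{f(x)}M$ be $\varepsilon$-close to $Df(x)$ for $x\in X$. Then some map $g$, $O(\varepsilon)$-close to $f$, agrees with $f$ on $X$ and outside a prescribed neighborhood of $X$, and equals $B_x$ in exponential charts near each $x\in X$.

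\subsection{Generic properties}
Fix a countable basis of open sets of $M$, closed under finite unions. Let $\cR$ be the set of maps $f$ such that:
\begin{enumerate}[label=(G\arabic*)]
\item all periodic orbits are hyperbolic and all connections are transverse;
\item every forward orbit visits the critical set at most $d$ times;
\item for every $U$ in the basis, if $f$ is a limit of maps having a hyperbolic periodic orbit in $U$, then $f$ has one; the same holds for transverse homoclinic orbits with closure in $U$.
\end{enumerate}
Property (G1) is generic by Shub's Kupka--Smale theorem for endomorphisms~\cite{Sh}, and (G2) by the theorem of Rovella and Sambarino~\cite{RS}. Property (G3) says that $f$ avoids the boundaries of countably many open sets. Hence $\cR$ is residual.

\begin{definition}
An invariant set $\Lambda$ of $f$ \emph{generates homoclinic orbits} if, for all neighborhoods $\cU$ of $f$ and $U_0$ of $\Lambda$, some $g\in\cU$ has a homoclinic orbit with closure in $U_0$.
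\end{definition}

\begin{lemma}\label{l.generate}
If $f\in\cR$ and $\Lambda$ generates homoclinic orbits, then the conclusion of Theorem~\ref{m.local} holds for $\Lambda$.
\end{lemma}

\begin{proof}
Consider an orbit of $g$ homoclinic to $P$. Its points outside $P$ are pairwise distinct and isolated in its closure, and only finitely many are critical. By Franks' lemma we can make the derivative invertible at these points, and then obtain transversality by changing it at one point. These perturbations are arbitrarily small. Now apply (G3).
\end{proof}

\subsection{Cycles}
A sequence $(z_n)$ has a \emph{jump} at time $n$ if $z_n\ne f(z_{n-1})$; the jump goes from $f(z_{n-1})$ and \emph{lands} at $z_n$. A \emph{link} from $P$ to $Q$, two hyperbolic periodic orbits, is a sequence with at most one jump which converges to $P$ in the past and to $Q$ in the future. We require the terms in the far past, and the landing point of the jump, to be non-periodic. Links without a jump are exactly connections. A \emph{cycle} based at $P_0$ consists of links $\gamma_i$ from $P_{i-1}$ to $P_i$, $1\le i\le k$, with $P_k=P_0$ and with at most one jump in total.

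\begin{lemma}\label{l.cycle}
Given a cycle based at $P_0$, there are maps $g$ arbitrarily close to $f$, equal to $f$ near $P_0$, and sequences in an arbitrarily small neighborhood of the cycle which converge to $P_0$ in both directions and are not contained in $P_0$. Each such sequence is an orbit of $g$, except that it may contain the jump of the cycle.
\end{lemma}

\begin{proof}
If $\gamma_i$ and $\gamma_j$, $i<j$, share a non-periodic point, splice them there and drop the links between them. If a link passes twice through a non-periodic point, delete the loop, which must contain the jump. After finitely many steps no non-periodic point occurs twice. The non-periodic points are isolated in the closure $X$ of the cycle.

For $0<i<k$, choose a non-periodic term $y$ of $\gamma_i$ such that the later terms form the forward orbit of $y$ and lie in $W^s_{loc}(P_i)$. Having done so, choose a non-periodic term $z$ of $\gamma_{i+1}$ which lies in $W^u_{loc}(P_i)$ together with all earlier terms. Take $z$ so far in the past that the term $f(z)$ precedes the jump and the term already chosen on $\gamma_{i+1}$, if any.

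By the Hartman--Grobman theorem there are orbit segments from a point $y'$ arbitrarily close to $f(y)$ to a point $z'$ arbitrarily close to $z$. They stay arbitrarily close to the closure of the part of the cycle from $f(y)$ to $z$, and only their last point is near $z$. Replace that part by such a segment, for each $i$. Then change $f$ in fixed balls isolating $y$ and $z$ in $X$, so that $y\mapsto y'$ and $z'\mapsto f(z)$. Each ball contains only one term of the new sequence, and the $C^1$ size of the change tends to zero.
\end{proof}

\section{A connecting lemma near a simple point}\label{s.tower}

\subsection{Simple points}
\begin{definition}
A point $w$ of an invariant set $\Lambda$ is \emph{simple} if it is not periodic and, for every $k\ge0$, the derivative at $f^k(w)$ is invertible and exactly one $\hx\in\hat\Lambda$ has $x_0=f^k(w)$.
\end{definition}

In this case $f^k(w)$ is the only preimage of $f^{k+1}(w)$ in $\Lambda$. The iterates of $w$ are distinct, since a first periodic iterate would have two preimages.

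We call $\Lambda$ \emph{irreducible} if no proper closed subset of $\Lambda$ is mapped onto $\Lambda$. The next lemma uses the argument by which Kolyada, Snoha and Trofimchuk~\cite{KST} show that minimal maps are almost one-to-one.

\begin{lemma}\label{l.simple}
Let $f\in\cR$ and let $\Lambda$ be irreducible. If no periodic point is isolated in $\Lambda$, then $\Lambda$ has a simple point.
\end{lemma}

\begin{proof}
All sets and preimages are taken in $\Lambda$. For $k,n\ge0$ and $j\ge1$, the set of $x$ such that $f^{-(n+k)}(f^k(x))$ has diameter less than $1/j$ is open. To see that it is dense, let $B'$ be open and non-empty, and take a non-empty open $B\subset f^{-n}(B')$ of diameter less than $1/j$. By irreducibility there is $y\notin f^{n+k}(\Lambda\setminus B)$. All its preimages under $f^{n+k}$ lie in $B$. If $z$ is one of them, then $x=f^n(z)\in B'$ belongs to our set.

There are countably many periodic points, so by Baire's theorem some non-periodic $x$ lies in all these sets. Each iterate of $x$ then has a unique past, and hence is not periodic. By (G2), a sufficiently high iterate is simple.
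\end{proof}

\subsection{Removing jumps}
Let $w$ be a simple point of $\Lambda$, and identify a neighborhood of $w$ with a subset of $T_wM$ by the exponential map. Suppose we are given a norm $\|\cdot\|$ on $T_wM$, a small open ball $V$ around $w$ for this norm, and a neighborhood $U$ of $\Lambda$. For a finite set $O$ and $y\in V$, put
$$
\rho_O(y)=\tfrac1{200}\dist\big(y,(O\cap V)\cup\partial V\big),
$$
the distance being measured with $\|\cdot\|$.

\begin{definition}
A sequence $(z_n)_{n\in\ZZ}$ in $U$ is \emph{$O$-admissible} for $g$ if at every jump both $g(z_{n-1})$ and $z_n$ lie in $V$, and $\|z_n-g(z_{n-1})\|\le\rho_O(g(z_{n-1}))$.
\end{definition}

\begin{proposition}\label{p.connect}
Let $w$ be a simple point of $\Lambda$, and let $\cU$, $U_0$ be neighborhoods of $f$, $\Lambda$. There is a norm $\|\cdot\|$ such that, for every small enough ball $V$, there are neighborhoods $\cV$ of $f$ and $U$ of $\Lambda$ with the following properties for all $g\in\cV$.
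\begin{enumerate}[label=(\alph*)]
\item If $g$ has a periodic $\emptyset$-admissible sequence, then some map in $\cU$ has a periodic orbit in $U_0$.
\item Let $O\subset U$ be a hyperbolic periodic orbit of $g$. Suppose that an $O$-admissible sequence with finitely many jumps converges to $O$ in both directions and is not contained in $O$. Then some map in $\cU$ has a homoclinic orbit with closure in $U_0$.
\end{enumerate}
\end{proposition}

It will be essential that the norm does not depend on $V$, and that nothing depends on $O$. We need Pugh's linear lemma~\cite{Pu,PR} in the following form, proved in the Appendix.

\begin{lemma}\label{l.pugh}
Let $T_k$, $k\ge0$, be isomorphisms from $T_wM$ onto Euclidean spaces, and let $\eta>0$. There are a norm $\|\cdot\|$ and endomorphisms $Q_0,\dots,Q_{N-1}$ of $T_wM$ such that $\sum_k Q_k$ is the identity, every partial sum $\sum_{i<k}Q_i$ has norm at most $2$, and
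$$
|T_kQ_kv|\le\eta\, m_k\|v\|,\qquad\text{where } m_k=\min_{\|u\|=1}|T_ku|.
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.connect}]
Choose $A>1$ so large that the following holds for all $g$ close to $f$. Suppose that finitely many small closed balls $B(p_i,AR_i)$ are disjoint, and $a_i,b_i\in B(p_i,R_i)$. Then there is a diffeomorphism $h$ supported in these balls with $h(a_i)=b_i$ and $g\circ h\in\cU$. Put
$$
D=100^d,\qquad L=A(2A+1)^{2D},\qquad \eta=1/(20L),
$$
and apply Lemma~\ref{l.pugh} to $T_k=Df^k(w)$.

Fix a small closed ball $V^+$ around $w$. For $g$ close to $f$ and $0\le k\le N$, the maps $g^k$ embed $V^+$ onto disjoint small subsets of $U_0$, and
\begin{equation}\label{e.bilip}
\tfrac12|T_k(y-y')|\le d(g^k(y),g^k(y'))\le2|T_k(y-y')|\qquad(y,y'\in V^+).
\end{equation}
Since $w$ is simple, for small $V$ the set $\Lambda\cap f^{-1}(f^k(\overline V))$ lies in the interior of $f^{k-1}(V^+)$, for $1\le k\le N$. By compactness, we can choose $\cV$ and $U\subset U_0$ so that $U\cap g^{-1}(g^k(V))\subset g^{k-1}(V^+)$ for $g\in\cV$. By injectivity,
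\begin{equation}\label{e.entry}
z\in U,\ y\in V,\ g(z)=g^k(y)\quad\Longrightarrow\quad z=g^{k-1}(y)\qquad(1\le k\le N).
\end{equation}

Let $(z_n)$ be the given sequence. The \emph{visit} at time $n$ is the pair formed by the \emph{arrival} $g(z_{n-1})$ and the \emph{departure} $z_n$. The \emph{shortcut} between times $i<j$ deletes $z_i,\dots,z_{j-1}$. It joins the arrival at time $i$ to the departure at time $j$, deletes the visits in between, and changes no other visit. In case (a) we regard the sequence as a finite cyclic one; shortcuts never make it empty.

In case (a), let $\Omega=V$. In case (b), obtain $\Omega$ by removing from $V$ small closed balls around the points of $O$. Put $\rho(y)=\frac1{100}\dist(y,T_wM\setminus\Omega)$. If the removed balls are small enough, every jump has its arrival $y$ in $\Omega$ and size at most $\rho(y)$. Only finitely many visits have their arrival in $\Omega$.

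\smallskip
\noindent\emph{Step 1: thinning the visits.}
Among the arrivals in $\Omega$, choose a maximal family $\{y_s\}$ such that $\|y_s-y_t\|>\min(\rho_s,\rho_t)$ for $s\ne t$, where $\rho_s=\rho(y_s)$. Give each visit with arrival in $\Omega$ a label $s$ such that the arrival is within $\rho_s$ of $y_s$. Make shortcuts between visits with equal labels until each label occurs at most once. The visit with label $s$ now has arrival $a_s$ and departure $b_s$, with
$$
\|a_s-y_s\|\le\rho_s,\qquad\|b_s-y_s\|\le3\rho_s .
$$
All other visits lie outside $\Omega$ and have no jump.

\smallskip
\noindent\emph{Step 2: spreading the jumps.}
Put $c_{s,k}=a_s+\sum_{i<k}Q_i(b_s-a_s)$, so that $\|c_{s,k}-y_s\|\le9\rho_s$. Starting at the visit $s$, the sequence reads $g^k(b_s)$, $0\le k\le N$. For $k<N$, replace $g^k(b_s)$ by $g^k(c_{s,k+1})$. This creates a visit of \emph{level} $k$, with arrival $p_{s,k}=g^k(c_{s,k})$. By \eqref{e.bilip}, its jump has size at most $r_{s,k}=8\eta m_k\rho_s$. By \eqref{e.entry}, the only visits in $g^k(\Omega)$ are those of level $k$, and in case (b) the orbit $O$ does not meet $g^k(\Omega)$.

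Since $Lr_{s,k}<m_k\rho_s/2$, inequality \eqref{e.bilip} shows that $B(p_{s,k},Lr_{s,k})$ is contained in the image under $g^k$ of the ball of radius $\rho_s$ around $c_{s,k}$, hence in $g^k(\Omega)$. If it contains $p_{t,k}$, then $\|y_s-y_t\|\le10\rho_s+9\rho_t$. As $\rho$ is $\frac1{100}$-Lipschitz, this gives $\rho_t\ge\rho_s/2$ and $\|y_s-y_t\|\le21\rho_s$. Comparing volumes, we get
\begin{equation}\label{e.count}
\#\{t: p_{t,k}\in B(p_{s,k},Lr_{s,k})\}\le D.
\end{equation}

\smallskip
\noindent\emph{Step 3: separating the supports.}
Fix a level $k$ and start from the closed balls $B(p_{s,k},r_{s,k})$. Whenever two balls of radii $R\ge R'$ have intersecting $A$-fold enlargements, replace them by the ball of radius $(2A+1)R$ concentric with the first. The new ball contains both. A ball formed from $n$ of the original ones has a center $p_{s,k}$ and radius at most $(2A+1)^{n-1}r_{s,k}$. We always have $n\le D$: a first ball with $n>D$ would have $n\le2D$ and contradict \eqref{e.count}. So the process ends with balls whose $A$-fold enlargements are disjoint and contained in $g^k(\Omega)$.

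Do this at every level, and then make shortcuts between visits lying in the same ball. In the end each enlarged ball contains at most one visit, whose arrival and departure both lie in the ball itself. Choose $h$ as above, sending each such arrival to its departure. The arrivals then form an orbit of $g\circ h\in\cU$ in $U_0$. This proves (a).

In case (b), the map $g\circ h$ equals $g$ near $O$, and the two tails of the sequence have not changed. An $O$-admissible sequence that reaches $O$ stays there, so the negative tail lies outside $O$. Thus the new orbit is homoclinic to $O$.
\end{proof}

\section{Minimal sets}\label{s.minimal}

This section is devoted to the main case of Theorem~\ref{m.local}.

\begin{main}\label{m.minimal}
For $f\in\cR$, every infinite minimal set $K$ generates homoclinic orbits.
\end{main}

\subsection{Structure of the proof}
We argue by contradiction, and fix neighborhoods $\cU$ of $f$ and $U_0$ of $K$ such that
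\begin{equation}\tag{H}
\text{no map in $\cU$ has a homoclinic orbit with closure in $U_0$.}
\end{equation}

The set $K$ is irreducible. Indeed, a proper closed subset mapped onto $K$ would contain a backward orbit, and hence an invariant set. By Lemma~\ref{l.simple}, $K$ has a simple point $w$. Since $w$ is recurrent, Proposition~\ref{p.connect}(a) applies for any choice of neighborhoods. Together with Franks' lemma and (G3), it gives distinct periodic orbits $O_j$ of $f$ in smaller and smaller neighborhoods of $K$.

Their periods $\tau_j$ tend to infinity, and by minimality $\hO_j\to\hK$ in the Hausdorff topology. So
$$
\Gamma=\hK\cup\bigcup_j\hO_j
$$
is compact, and its periodic points are isolated in it. We pass freely to subsequences, without renaming $\Gamma$. In particular, we assume that the invariant probabilities $\mu_j$ of $\hO_j$ converge to a measure $\mu$ on $\hK$. Minimality also gives \emph{bounded return times}: for every neighborhood of $w$ there is $R$ such that, for large $j$, any $R$ consecutive points of $O_j$ meet that neighborhood.

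By an \emph{approximating cocycle} we mean a continuous family of linear maps $B_\hx:T_{x_0}M\to T_{x_1}M$, $\hx\in\Gamma$, which equals $Df$ on $\hK$ and is invertible on each $\hO_j$. The \emph{exponents} of a cocycle on $O_j$ are the numbers $\tau_j^{-1}\log|\zeta|$, where $\zeta$ runs over the eigenvalues at the period.

In Section~\ref{ss.domination} we get uniform domination on the orbits $O_j$. In Section~\ref{ss.center} we deduce that $\hK$ has a neutral one-dimensional center. In Section~\ref{ss.steering} we construct an admissible homoclinic sequence, which contradicts (H).

\subsection{Domination}\label{ss.domination}
We call a splitting $E\oplus F$ \emph{dominated} for $B$, with constants $\alpha>0$ and $N_0\ge1$, if $BE\subset E$, $BF=F$, and for unit vectors $s\in E$ and $u\in F$ at the same point,
\begin{equation}\label{e.dom}
|Bu|\ge\alpha,\qquad\dist(u,E)\ge\alpha,\qquad|B^{N_0}s|\le\tfrac12|B^{N_0}u|.
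\end{equation}
Either bundle may be zero, and $B|_E$ may be singular. The next lemma adapts arguments of Ma\~n\'e~\cite{Ma}, Pujals--Sambarino~\cite{PS} and Wen~\cite{W02}.

\begin{lemma}\label{l.dom}
There are $\varepsilon_0,\alpha,N_0$ with the following property for all large $j$. If $B$ is an invertible cocycle on $O_j$ with $\|B-Df\|\le\varepsilon_0$ and with no zero exponent, then its stable and unstable bundles $E,F$ satisfy \eqref{e.dom}.
\end{lemma}

\begin{proof}
Fix $V,\cV,U$ as in Proposition~\ref{p.connect}. Take $\varepsilon_0<1$ so small that the two perturbations of size $O(\varepsilon_0)$ made below stay in $\cV$. Put $L=\max\|Df\|+1$ and $\alpha=\varepsilon_0/L$, and choose $N_0$ with $(1-\alpha^2)^{N_0}\le\alpha^2/4$. Write $O=O_j=(p_n)$ and $\tau=\tau_j$.

We claim that for large $j$ there are no vectors $v_k\in T_{p_k}M$, $0\le k\le m$, with $1\le m\le N_0+2$, such that
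\begin{equation}\label{e.chain}
v_0\in F\setminus\{0\},\qquad v_m\in E,\qquad|v_{k+1}-Bv_k|\le\varepsilon_0|v_k|.
\end{equation}
Suppose there are. Stopping at the first zero vector, we may assume that $v_k\ne0$ for $k<m$. Extend $(v_n)$ to $\ZZ$ using $B$ and $B^{-1}$; then $v_n\to0$ in both directions.

For each $i\ne0$, choose $\lambda_i\in\{1,5,\dots,5^m\}$ such that
\begin{equation}\label{e.dodge}
\lambda_i|v_{k+i\tau}|\notin\big[\tfrac12|v_k|,2|v_k|\big]\qquad(0\le k<m).
\end{equation}
This is possible because each $k$ excludes at most one value. Take $\lambda_i=1$ for large $|i|$, and put $\lambda_0=1$. If $\tau$ is large, bounded return times give positive numbers $s_n$ with the following properties: $s_n=\lambda_i$ for $i\tau\le n\le i\tau+m$; we have $s_n\ne s_{n-1}$ only finitely often and only when $p_n\in V$; and $|s_n/s_{n-1}-1|\le1/300$.

By Franks' lemma, make the map equal to $B$ in exponential charts near $O$. Put $z_n=\exp_{p_n}(ts_nv_n)$, with $t>0$ small. For $0\le k<m$, condition \eqref{e.dodge} shows that the ball of radius $t|v_k|/3$ around $z_k$ contains no other term of the sequence and no point of $O$. A second perturbation of size $O(\varepsilon_0)$, supported in these balls, sends $z_k$ to $z_{k+1}$. The remaining jumps occur when $s_n\ne s_{n-1}$. At such a jump, the ratio of its size to the distance from the arrival to $p_n$ tends to $|s_n/s_{n-1}-1|$ as $t\to0$. So $(z_n)$ is $O$-admissible for small $t$, and Proposition~\ref{p.connect}(b) contradicts (H). This proves the claim.

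With $m=1$, the claim gives $\dist(Bu,E)>\varepsilon_0|u|$ for non-zero $u\in F$. This implies the first two inequalities in \eqref{e.dom}. If the third fails for $s$ and $u$, put
\begin{gather*}
v_0=B^{-1}u,\qquad v_{N_0+2}=\alpha B^{N_0+1}s,\\
v_{k+1}=(1-\alpha^2)^kB^ku+\alpha B^ks\quad(0\le k\le N_0).
\end{gather*}
The first error in \eqref{e.chain} is $\alpha\le\varepsilon_0|v_0|$. For $k<N_0$, the error after $v_{k+1}$ is at most $L\alpha^2(1-\alpha^2)^k|B^ku|\le L\alpha|v_{k+1}|$, by the angle estimate. The last error is at most $\frac14L\alpha^2|B^{N_0}u|$, while $|v_{N_0+1}|\ge\frac14\alpha|B^{N_0}u|$. Hence \eqref{e.chain} holds, a contradiction.
\end{proof}

\begin{lemma}\label{l.oneexponent}
There is $t_0>0$ such that, for large $j$, an invertible cocycle on $O_j$ with $\|B-Df\|\le\varepsilon_0/2$ has at most one exponent in $[-t_0,t_0]$, counted with multiplicity.
\end{lemma}

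\begin{proof}
Take $t_0<\log2/(4N_0)$ so small that multiplication by $e^t$, $|t|\le2t_0$, changes a linear map of norm at most $\max\|Df\|+1$ by less than $\varepsilon_0/4$. Suppose there are two exponents in $[-t_0,t_0]$.

If one of them comes from a non-real eigenvalue, we make it real as in~\cite[Lemma 6.6]{BC}. Orient the corresponding invariant planes so that $B$ preserves orientation, and compose $B$ at each point with the rotation of angle $\beta$ in the plane. Let $P_n$ be the return map of the plane at the $n$th point, normalized to have determinant one. As long as its trace is $2\cos\omega$ with $0<\omega<\pi$, the derivative of the trace in $\beta$ is $\sum_n\tr(JP_n)$, where $J$ is the rotation by $\pi/2$. For a matrix $P=(P_{ik})$ with this trace and determinant,
$$
\tr(JP)^2=(P_{12}-P_{21})^2\ge-4P_{12}P_{21}\ge4-(\tr P)^2=4\sin^2\omega .
$$
The maps $P_n$ are conjugate by orientation preserving maps, so the numbers $\tr(JP_n)$ have the same sign. Therefore $|d\omega/d\beta|\ge\tau_j$. For some $\beta\le\pi/\tau_j$ we obtain a double real eigenvalue with the same modulus as before.

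In all cases, a further arbitrarily small perturbation gives two distinct exponents in $(-2t_0,2t_0)$. Multiply the cocycle by a scalar so that they get opposite signs and no exponent is zero. Lemma~\ref{l.dom} then shows that they differ by at least $\log2/N_0>4t_0$, a contradiction.
\end{proof}

\begin{lemma}\label{l.limit}
Let $B$ be an approximating cocycle which has dominated splittings on the orbits $O_j$, with constants and dimensions independent of $j$. Then these extend to a continuous dominated splitting $E\oplus F$ on $\Gamma$. For $\hx\in\hK$, the space $E(\hx)$ depends only on $x_0$.
\end{lemma}

\begin{proof}
Taking limits gives a splitting satisfying \eqref{e.dom} along each orbit in $\hK$. We show that it is unique. Let $E'\oplus F'$ be another one along the same forward orbit, with the same dimensions. If $E\ne E'$, take $v\in E'\setminus E$ and $v'\in E\setminus E'$. Their iterates are non-zero, and \eqref{e.dom} shows that both $|B^{kN_0}v|/|B^{kN_0}v'|$ and its inverse tend to infinity. So $E=E'$. If the pasts also agree, then $F'$ is the graph of uniformly bounded linear maps $G_n:F\to E$, and $\|G_0\|\le2^{-k}\|G_{-kN_0}\|$ gives $F=F'$. Continuity follows from uniqueness.
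\end{proof}

\subsection{The center is one-dimensional and neutral}\label{ss.center}
Let $E\oplus F$ be a continuous dominated splitting on $\hK$. A continuous function $\theta$ on $\hK$ \emph{separates} it if, for some $C,a>0$ and all $n\ge0$,
$$
\|Df^n|_E\|\le Ce^{S_n\theta-an},\qquad m(Df^n|_F)\ge C^{-1}e^{S_n\theta+an}.
$$
The condition on a zero bundle is void. The following is a version of Liao's selecting lemma~\cite{Liao,W08}, combined with the shadowing of quasi-hyperbolic strings~\cite{Gan}.

\begin{lemma}\label{l.liao}
For a given splitting, the integrals $\int\theta\,d\nu$, where $\theta$ is separating and $\nu$ is an invariant probability on $\hK$, are all positive or all negative.
\end{lemma}

\begin{proof}
Both the separating functions and the invariant measures form convex sets. So it suffices to exclude $\int\theta\,d\nu=0$. Suppose this equality holds. If all invariant integrals of $\theta$ vanish, then $S_n\theta/n\to0$ uniformly, and we may replace $\theta$ by $0$. Otherwise, adding a small constant, we may assume that $\theta$ has ergodic integrals of both signs.

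Choose continuous adapted norms and $a>0$ with $\|Df|_E\|\le e^{\theta-2a}$ and $m(Df|_F)\ge e^{\theta+2a}$. A \emph{string} is a segment $\hy,\dots,\sigma^\ell\hy$ in $\hK$, $\ell\ge1$, together with numbers $b_0,\dots,b_\ell\le0$ such that
$$
b_0=b_\ell=0,\qquad|b_{i+1}-b_i-\theta(\sigma^i\hy)|\le a.
$$

\noindent\emph{Step 1: for every $\delta>0$ there is a cyclic sequence of strings, each ending within $\delta$ of the start of the next.}
If $\theta=0$, this follows from recurrence. Otherwise take $\hx$ typical for an ergodic measure with negative integral, and define $s_n$, $n\in\ZZ$, by $s_0=0$ and $s_{n+1}-s_n=\theta(\sigma^n\hx)$. Call $n$ a \emph{record} if $s_i\le s_n$ for all $i\ge n$. The records are unbounded in both directions. If $n<n'$ are consecutive records, then $s_i\le s_{n'}$ for all $i>n$. We call $n'-n$ the \emph{order} of $n'$.

For each $k$, consider the open set of points $\hy$ with $\sum_{i=1}^l\theta(\sigma^{-i}\hy)>0$ for $1\le l\le k$. It is not empty: on an orbit typical for a measure with positive integral, take the earliest time $n\le0$ at which the analogue of $s_n$ attains its maximum over $n\le0$. By minimality, the orbit of $\hx$ visits this set with gaps at most some $L_k$. The $k$ times preceding a visit are not records. Hence for every record $n$ there is a record $n''\in[n-L_k,n]$ of order larger than $k$.

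Let $n<n'$ be consecutive records and take $n''$ as above. Since $s_{n'}\ge s_{n+1}$, the number $\Delta=s_{n''}-s_{n'}$ lies in $[0,(L_k+1)\max|\theta|]$. Put
$$
b_i=s_i-s_{n''}+\Delta\,\frac{\max(0,i-n)}{n'-n}\qquad(n''\le i\le n').
$$
These numbers are non-positive and vanish at both ends. So the segment from $n''$ to $n'$ is a string once the order of $n'$ is large compared with $L_k$.

Let $Z_k$ be the closure of the set of points $\sigma^n\hx$ with $n$ a record of order larger than $k$, and let $Z=\bigcap Z_k\ne\emptyset$. Choose $k$ such that $Z_k$ lies within $\delta/3$ of $Z$. We have shown that for each $z\in Z$, some string starts within $\delta/3$ of a point of $Z$ and ends within $\delta/3$ of $z$. Iterate this backwards until two of the points of $Z$ obtained are within $\delta/3$ of each other. This gives the cyclic sequence.

\smallskip
\noindent\emph{Step 2: shadowing.}
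Along a bi-infinite concatenation of strings, use the charts $v\mapsto\exp(e^{b_i}v)$. Within a string, the derivative of $f$ at the origin contracts $E$ by $e^{-a}$ and expands $F$ by $e^a$. Since $b_i\le0$ and the increments of $b_i$ are bounded, the non-linear part has a small Lipschitz constant on a ball of fixed radius. At a junction we have $b_i=0$, and the change of charts is close to a block diagonal isometry. So there is $\delta_0>0$ such that Lemma~\ref{l.HP} applies whenever the errors at the junctions are at most $\delta_0$, and the resulting orbit has its closure in $U_0$.

By uniqueness, the cyclic sequences from Step 1 give periodic orbits of $f$ within $O(\delta)$ of $K$. As $\delta\to0$, infinitely many of them are distinct. Choose two distinct ones with $\delta<\delta_0/2$ whose cyclic sequences have starting points within $\delta_0/2$ of each other. Follow one sequence in the past and the other in the future. Lemma~\ref{l.HP} gives a connection from each periodic orbit to the other. Now Lemma~\ref{l.cycle} contradicts (H).
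\end{proof}

\begin{proposition}\label{p.center}
After passing to a subsequence, there are an approximating cocycle $B$ and a continuous invariant splitting $E^s\oplus E^c\oplus E^u$ on $\Gamma$, with $\dim E^c=1$. There are continuous norms on these bundles, a constant $0<a\le1/10$ and a continuous function $c$ on $\Gamma$ such that
$$
\|B|_{E^s}\|\le e^{-10a},\qquad\|B|_{E^c}\|=e^c,\qquad|c|\le a,\qquad m(B|_{E^u})\ge e^{10a}.
$$
On $\hK$, the function $c$ depends only on $x_0$, and $S_nc/n\to0$ uniformly.
\end{proposition}

\begin{proof}
\emph{Step 1: along a subsequence, some approximating cocycle has an exponent tending to zero.}
Suppose not. By Lemmas~\ref{l.dom} and~\ref{l.limit}, the hyperbolic splittings of $Df$ on the orbits $O_j$ extend, along a subsequence, to a dominated splitting $E\oplus F$ on $\Gamma$. Following Ma\~n\'e~\cite{Ma}, we show that for some $N$,
\begin{equation}\label{e.mean}
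\int\log\|Df^N|_E\|\,d\mu<0<\int\log m(Df^N|_F)\,d\mu,
\end{equation}
where the inequality for a zero bundle is omitted. Each inequality passes to multiples of $N$, so we may treat them separately.

Suppose the first fails for all $N$. Fix a small $\varepsilon>0$ and an integer $N$. The function $\varphi_N=\log\max(\|Df^N|_E\|,\varepsilon^N)$ is continuous on $\Gamma$, so $\int\varphi_N\,d\mu_j\ge-1$ for large $j$. With a suitable starting point, $O_j$ splits into blocks of length $N$ and a shorter remainder, and the sum of $\varphi_N$ over the blocks is at least $-\tau_j/N$.

We make three changes to the cocycle on $E$. First, on the remainder and on each block whose product has norm less than $\varepsilon^N$, we raise all singular values of the individual maps to at least $\varepsilon$. Next, we follow a vector around the orbit. Before each block and before the remainder, we insert a rotation of angle at most $\varepsilon$, so that the vector has a component of relative size at least $\varepsilon/2$ in the most expanded direction. The return map $P$ on $E$ now satisfies
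$$
\|P\|\ge(\varepsilon/2)^{\tau_j/N+1}e^{-\tau_j/N}\varepsilon^N .
$$
Finally, take $G$ of norm one with $\tr(GP)=\|P\|$, and compose with $I\pm\varepsilon G$. For one of the signs, the trace becomes at least $\varepsilon\|P\|$ in modulus.

The total change is $O(\varepsilon)$ at each point, and the top exponent on $E$ is now at least $-(1+\log(2/\varepsilon))/N-o(1)$ as $j\to\infty$. If it is positive, interpolate with $Df$ to make it zero; an arbitrarily small perturbation then restores invertibility. Letting $\varepsilon\to0$ and $N/\log(1/\varepsilon)\to\infty$, with $j$ large at each stage, contradicts our assumption. The second inequality in \eqref{e.mean} follows in the same way from the inverse cocycle on $F$, which is bounded and has a bounded inverse.

Take $N$ in \eqref{e.mean} to be a multiple of $N_0$, and put
$$
\varphi=\max\big(\tfrac1N\log\|Df^N|_E\|,-T\big),\qquad\psi=\tfrac1N\log m(Df^N|_F).
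$$
If $E=0$, then $\varphi=-T$; if $F=0$, let $\psi$ be a large positive constant. For large $T$ we have $\varphi\le\psi-\log2/N_0$ and $\int\varphi\,d\mu<0<\int\psi\,d\mu$. Averaging over the $N$ ways of cutting an orbit into blocks gives
$$
\log\|Df^n|_E\|\le S_n\varphi+O(1),\qquad\log m(Df^n|_F)\ge S_n\psi-O(1).
$$
So $\varphi+t$ and $\psi-t$ are both separating for small $t>0$. This contradicts Lemma~\ref{l.liao}.

\smallskip
\noindent\emph{Step 2: the splitting.}
Let $B$ be an approximating cocycle with an exponent $\chi_j\to0$ on $O_j$. By Lemma~\ref{l.oneexponent}, the other exponents lie outside $[-t_0,t_0]$. Apply Lemma~\ref{l.dom} to $e^{\pm t_0/2}B$, and then Lemma~\ref{l.limit}. Along a subsequence we get dominated splittings $E^s\oplus E^{cu}$ and $E^{cs}\oplus E^u$ on $\Gamma$, where $E^c=E^{cs}\cap E^{cu}$ is a line bundle.

Give $E^c$ the norm $\dist(\cdot,E^s)$, and let $c=\log\|B|_{E^c}\|$. This is the logarithm of the expansion on $E^{cs}/E^s$, so on $\hK$ it depends only on $x_0$. Also $\int c\,d\mu=\lim\chi_j=0$. For small $t>0$, the function $c-t$ separates the first splitting and $c+t$ separates the second. By Lemma~\ref{l.liao}, every invariant probability $\nu$ on $\hK$ satisfies $-t<\int c\,d\nu<t$. Hence all these integrals vanish, and $S_nc/n\to0$ uniformly on $\hK$.

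By domination, there are adapted norms with $\|B|_{E^s}\|\le e^{c-11a}$ and $m(B|_{E^u})\ge e^{c+11a}$, for some $0<a\le1/10$. Let $b$ be a continuous function on $M$ which equals $\frac1N\sum_{n<N}S_nc$ on $K$, and multiply all the norms by $e^{b(x_0)}$. On $\hK$ this replaces $c$ by $S_Nc/N$. For large $N$ we get $|c|\le a$ on $\Gamma$, after discarding finitely many $O_j$.
\end{proof}

\subsection{Steering a plaque and proof of Theorem~\ref{m.minimal}}\label{ss.steering}
From now on we use the norm $|v|=\max(|v^s|,|v^c|,|v^u|)$ given by Proposition~\ref{p.center}. The \emph{$r$-box} at $\hy\in\Gamma$ is the image under $\exp_{y_0}$ of the closed ball of radius $r$. We state two lemmas, \ref{l.pairs} and~\ref{l.correct}, whose proofs are given in Section~\ref{ss.lemmas}.

\subsubsection{Stable and unstable pairs}
For nearby distinct points $\hx,\hy\in\Gamma$, write $v(\hx,\hy)=\exp_{y_0}^{-1}(x_0)$, decomposed in the splitting at $\hy$. The pair is
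\begin{itemize}
\item \emph{unstable} if $|v^u|=|v|\ne0$;
\item \emph{stable} if $|v^s|=|v|$;
\item \emph{central} otherwise, that is, if $|v^c|>\max(|v^s|,|v^u|)$.
\end{itemize}
Note that two different pasts of the same point form a stable pair.

Put $v_n=v(\sigma^n\hx,\sigma^n\hy)$. After discarding finitely many $O_j$, there is $r_0>0$ such that $|v_{n+1}-Bv_n|$ is a very small multiple of $|v_n|$ whenever $|v_n|\le r_0$. Comparing components, we get for such $n$:
\begin{equation}\label{e.cones}
\begin{aligned}
&\text{unstable at time }n&&\Longrightarrow\ \text{unstable at time $n+1$, and }|v_{n+1}|\ge e^{9a}|v_n|;\\
&\text{stable at time }n+1&&\Longrightarrow\ \text{stable at time $n$, and }|v_{n}|\ge e^{9a}|v_{n+1}|.
\end{aligned}
\end{equation}
Thus an unstable pair leaves the $r_0$-boxes in the future, and a stable pair leaves them in the past.

\begin{lemma}\label{l.pairs}
The set $\hK$ contains non-central pairs at arbitrarily small distance $\hd$.
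\end{lemma}

\subsubsection{Plaques}
Let $r>0$ be small. A \emph{$u$-plaque} at $\hq\in\Gamma$ is the image under $\exp_{q_0}$ of the graph of a $\frac12$-Lipschitz map $G$ from the ball of radius $r$ in $E^u$ to $E^{cs}$, with $|G(0)|\le r/2$. The number $|G(0)|$ is its \emph{offset}. An \emph{$s$-plaque} is defined in the same way, with $G$ going from $E^s$ to $E^{cu}$; it is a point if $E^s=0$. A \emph{wide plaque} is defined with radius $e^{5a}r$ and Lipschitz constant $\frac12e^{-5a}$. Plaques lie in the $r$-box, and wide plaques lie in the $2r$-box.

We use two standard properties of Lipschitz graphs.

\begin{enumerate}[label=(P\arabic*)]
\item Let $0<\varepsilon\le a$. Suppose that $g(q_0)=q_1$, and that on the $2r$-box at $\hq$ the map $g$ reads $B+\varphi$, where $\varphi$ has a Lipschitz constant that is small in terms of $a$ and $\varepsilon$. Let $\delta\le r/4$. Then the image of a $u$-plaque at $\hq$ with offset $\delta$ contains a wide $u$-plaque at $\sigma\hq$ with offset at most $e^{c(\hq)+\varepsilon}\delta$. The preimage of an $s$-plaque at $\sigma\hq$ with offset $\delta$ contains a wide $s$-plaque at $\hq$ with offset at most $e^{-c(\hq)+\varepsilon}\delta$.

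\item There is $\vartheta>0$ such that the following holds for all small $r$. Let $D$ be a wide plaque at $\hq$ with offset at most $\vartheta r$. Suppose that $\hd(\hq,\hq')\le\vartheta$ and $d(q_0,q'_0)\le\vartheta r$. Let $\Phi$ fix $q_0$, with $\Phi-\mathrm{id}$ being $\vartheta$-Lipschitz on the $2r$-box at $\hq$. Then, in the chart at $\hq'$, the set $\Phi(D)$ is a $\frac12$-Lipschitz graph which contains a plaque.
\end{enumerate}

Property (P1) is the graph transform, together with $\|B|_{E^{cs}}\|=m(B|_{E^{cu}})=e^c$. It does not require $g$ to be invertible: the preimage of the graph of $G$ is obtained by solving the contraction equation
$$
u=(B|_{E^{cu}})^{-1}\big(G(Bs+\varphi^s(s,u))-\varphi^{cu}(s,u)\big)
$$
for $u\in E^{cu}$. Property (P2) holds because the change of charts is close to a block diagonal isometry, and wide plaques have room to spare in both radius and slope. If $v$ is any point of the graph in (P2), with component $v'$ in the base and component $v''$ in the complementary bundle, then
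\begin{equation}\label{e.offset}
\text{offset}\le|v''|+\tfrac12|v'|\le\tfrac32|v|.
\end{equation}

\subsubsection{Choice of the parameters}
The order of the choices matters, so we list them.
\begin{enumerate}
\item The norm $\|\cdot\|$ is given by Proposition~\ref{p.connect} for $w$, $\cU$ and $U_0$.

\item Only one point of $\Gamma$ lies over $w$. So the points of $\Gamma$ lying over a small ball $V$ are $\vartheta$-close to one another. Moreover, there is $C_1\ge1$, independent of the small ball $V$, such that for each such point $\hq$ the chart $\exp_{q_0}^{-1}$ is $C_1$-bi-Lipschitz from $(V,\|\cdot\|)$ to $(T_{q_0}M,|\cdot|)$. Put
$$
\kappa=\min(\tfrac12,\vartheta/C_1^2),\qquad\eta=\kappa/(1200\,C_1^2).
$$

\item Fix such a ball $V$, and the neighborhoods $\cV$ and $U$ of Proposition~\ref{p.connect}. Let $V'$ be the concentric ball of half the radius, and let $R$ bound the return times of the orbits $O_j$ to $V'$.

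\item Put $\varepsilon=\min(a,\eta/(4R))$. Take $r<r_0/2$ so small that (P2) holds, and that (P1) holds along $O_j$ whenever $j$ is large and $g$ is close enough to $f$ and equal to $f$ on $O_j$. We also require the $2r$-boxes along $O_j$ to lie in $U$ for large $j$, and those at points over $V'$ to lie in $V$. The proof of Lemma~\ref{l.correct} imposes one more upper bound on $r$, independent of $j$.

\item Take $\delta_1>0$ much smaller than $\vartheta r$, and $C_2\ge1$, with the following property for large $j$. If $q_0,\dots,q_{n-1}\in O_j$ is an orbit segment except for jumps inside $V$ of norm at most $2C_1\delta_1$, then
\begin{equation}\label{e.neutral}
\Big|\sum_{i<n}c(q_i)\Big|\le\varepsilon n+\log C_2 .
\end{equation}
\end{enumerate}
To justify (5), regard $c|_\hK$ as a function on $K$ and extend it continuously to $M$. On $O_j$, this extension differs from $c$ by an amount tending to zero. Choose $N$ with $|S_Nc|\le\varepsilon N/2$ on $K$. For small $\delta_1$ and large $j$, uniform continuity bounds the sum over any $N$ consecutive terms by $\varepsilon N$, and \eqref{e.neutral} follows.

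\begin{lemma}\label{l.correct}
Let $O=O_j$, and let $D$ be a wide plaque at $q\in O\cap V'$ with offset $\delta\le\delta_1$. Then there are a point $q'\in O\cap V$ with $\|q-q'\|\le2C_1\delta$, and a map $\Phi:V\to V$ with
\begin{equation}\label{e.push}
\|\Phi(z)-z\|\le\min\big(\rho_O(z),\rho_O(\Phi(z))\big),
\end{equation}
such that $\Phi(D)$ contains a plaque of the same type at $q'$ with offset at most $e^{-\eta}\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{m.minimal}]
Put $\delta_*=\delta_1/(4C_2)$. By Lemma~\ref{l.pairs}, take a non-central pair $\hx,\hy\in\hK$ with $\hd(\hx,\hy)$ very small. Below, the upper sign refers to an unstable pair and the lower sign to a stable pair.

Let $n_1$ be the first $n>0$ such that $x_{\pm n}$ lies outside the $2r$-box at $\sigma^{\pm n}\hy$. By \eqref{e.cones}, $n_1$ is finite and $|v(\hx,\hy)|\le2re^{-9a(n_1-1)}$. Moreover $n_1\to\infty$ as $\hd(\hx,\hy)\to0$. Hence we may choose the pair so that
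\begin{equation}\label{e.start}
\hd(\hx,\hy)<\vartheta\min(1,r),\qquad2|v(\hx,\hy)|\,e^{2an_1}<\delta_* .
\end{equation}
For large $j$ there are $\hp,\hq\in\hO_j$ so close to $\hx,\hy$ that they also satisfy \eqref{e.start}, and that $p_{\pm n_1}$ lies outside the $r$-box at $\sigma^{\pm n_1}\hq$. Write $O=O_j$.

By Franks' lemma, choose $g$ equal to $f$ on $O$, with derivative $e^{t}B$ along $O$, where $t=-\chi_j\mp1/j$. Then $g\to f$ as $j\to\infty$. Fix $j$ so large that $g\in\cV$ and that (P1) and \eqref{e.neutral} hold. The orbit $O$ is hyperbolic for $g$. Its stable bundle is $E^{cs}$ in the unstable case, and its unstable bundle is $E^{cu}$ in the stable case.

We construct $u$-plaques $D_0,D_1,\dots$ in the unstable case, and $s$-plaques $D_0,D_{-1},\dots$ in the stable case, all based at points of $O$.

\smallskip
\noindent\emph{The first $n_1$ steps.}
The fixed point of the graph transform around $O$ is the local strong unstable, respectively strong stable, manifold $W$ of $\hp$ for $g$. It is a wide plaque with offset zero. Each of its points has a backward, respectively forward, orbit in the $2r$-boxes which is asymptotic to $\hp$. By (P2) and \eqref{e.offset}, $W$ contains a plaque $D_0$ at $\hq$ with offset at most $2|v(\hp,\hq)|$. Apply (P1) $n_1$ times. By \eqref{e.start}, we obtain plaques $D_{\pm n}$ at $\sigma^{\pm n}\hq$, $n\le n_1$, with offsets less than $\delta_*$.

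\smallskip
\noindent\emph{The later steps.}
At each further step, apply (P1) to get a wide plaque. If its base point lies in $V'$, correct it by Lemma~\ref{l.correct}. Otherwise just restrict it to a plaque.

There is a correction in any $R$ consecutive steps. As long as the offsets are at most $\delta_1$, the points at which $c$ is evaluated in (P1), listed in increasing time, form a sequence to which \eqref{e.neutral} applies. After $n$ further steps the offset is therefore at most
$$
\delta_*\,C_2\exp\big(2\varepsilon n-\eta\lfloor n/R\rfloor\big)\le\tfrac12\delta_1e^{-\eta n/(2R)}.
$$
One application of (P1) at most doubles the offset. By induction the construction never stops, and the offsets tend to zero.

\smallskip
\noindent\emph{The homoclinic sequence.}
In the unstable case, the local stable manifolds of the points of $O$ are finitely many disks tangent to $E^{cs}$. Since the offsets tend to zero, some $D_m$, $m>n_1$, meets one of them. Trace the intersection point back through the plaques to $D_0\subset W$, and complete the sequence by its backward orbit asymptotic to $\hp$ and its forward orbit in $W^s_{loc}(O)$. In the stable case, some $D_{-m}$, $m>n_1$, meets $W^u_{loc}(O)$, and we trace the intersection point forward to $D_0\subset W$.

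In both cases we obtain a sequence $(z_n)$ in $U$ which converges to $O$ in both directions and has finitely many jumps. Each jump goes from a point $z$ to $\Phi(z)$, or from $\Phi(z)$ to $z$. By \eqref{e.push}, the sequence is $O$-admissible.

If it were contained in $O$, it would have no jumps, and being asymptotic to $\hp$ it would equal $\hp$. This is impossible, because $z_{\pm n_1}\in D_{\pm n_1}$ lies in the $r$-box at $\sigma^{\pm n_1}\hq$. Proposition~\ref{p.connect}(b) now contradicts (H).
\end{proof}

\subsection{Proof of Lemmas~\ref{l.pairs} and~\ref{l.correct}}\label{ss.lemmas}

\begin{proof}[Proof of Lemma~\ref{l.pairs}]
The idea is that otherwise $\Gamma$ is locally a subset of a line, which forces the periods $\tau_j$ to repeat. Compare the center manifold theorem of~\cite{BC16} for sets without strong connections.

Let $L>1$ be a Lipschitz constant for $\sigma^{\pm1}$. Suppose that all pairs in $\hK$ with $0<\hd\le\delta$ are central, where $\delta$ is small. We first show that all sufficiently close pairs in $\Gamma$ are central. If not, take non-central pairs in $\Gamma$ with distances tending to zero. Since periodic points are isolated, the orbits of these points approach $\hK$. Iterate each pair, forwards if it is unstable and backwards if it is stable, until the distance first exceeds $\delta/L$. By \eqref{e.cones} this happens, and the pair is still non-central. A limit of these pairs is a non-central pair in $\hK$ with $\delta/L\le\hd\le\delta$, a contradiction.

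For a central pair $(\hx,\hy)$, the direction of $v^c$ in $E^c(\hy)$ tells on which \emph{side} of $\hy$ the point $\hx$ lies. For close pairs, sides are transported by $B$. If $\hx,\hx'$ are distinct and close to $\hy$, then $v(\hx,\hy)-v(\hx',\hy)$ equals $v(\hx,\hx')$ up to a small relative error. So there is $\delta'>0$ such that $\hx\mapsto v^c(\hx,\hy)$ embeds the closed $\delta'$-ball of $\Gamma$ around $\hy$ into a line, compatibly with sides. This defines when a point lies \emph{between} two others. The relation does not depend on the ball used, and $\sigma^{\pm1}$ preserves it for triples of small diameter.

By compactness, there is $0<\delta''<\delta'/(10L)$ such that any point between two $\delta''$-close points lies within $\delta'/(10L)$ of them. A \emph{gap} is a pair of distinct points at distance at most $\delta''$ with no point of $\Gamma$ between them. We call it \emph{small} if the distance is at most $\delta''/L$, and \emph{large} otherwise. The image of a small gap is a gap.

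There are only finitely many large gaps. Otherwise a sequence of distinct large gaps would converge to a pair of distinct points. Two late terms would then define distinct overlapping intervals in one line, and one interval would contain an endpoint of the other in its interior.

Call $\hO_j$ \emph{exceptional} if it contains an endpoint of a large gap. Fix $\hy\in\hK$ and a periodic point $\hp\in\Gamma$ very close to it. The set $J$ consisting of $\hp$, $\hy$ and the points between them has diameter less than $\delta''/L$ and meets no exceptional orbit. Let $\tau$ be twice the period of $\hp$. Then $\sigma^\tau$ fixes $\hp$ and preserves its sides.

Since $\hp$ is isolated, there is a next point $\hp'\in J$ in the direction of $\hy$, and $(\hp,\hp')$ is a small gap. The orbit of $\hp$ is not exceptional, so all forward iterates of this gap are small gaps. Thus $\sigma^\tau\hp'$ is the neighbor of $\hp$ on the same side as $\hp'$, that is, $\sigma^\tau\hp'=\hp'$. Since $\sigma^\tau$ fixes the gap, it also preserves the sides of $\hp'$. The point $\hp'$ is periodic, hence isolated and different from $\hy$, so we can repeat the argument. We obtain infinitely many fixed points of $\sigma^\tau$ in $\Gamma$, which contradicts $\tau_j\to\infty$.
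\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.correct}]
If another point of $O$ is much closer to the plaque than $q$, we make it the new base point. If not, there is room to push the plaque towards $q$. Let $D$ be the graph of $G$, and put $y=\exp_q(G(0))$. Then $\|y-q\|\le C_1\delta$.

Suppose first that $|\exp_{q'}^{-1}(y)|\le\delta/3$ for some $q'\in O\cap V$. Then $\|q-q'\|\le2C_1\delta$. Take $\Phi=\mathrm{id}$. By (P2) and \eqref{e.offset}, $D$ contains a plaque at $q'$ with offset at most $\delta/2\le e^{-\eta}\delta$.

Otherwise $\delta>0$, and $y$ is at distance at least $\delta/(3C_1)$ from $O\cap V$ for the norm $\|\cdot\|$. The same holds for $\partial V$, since $q\in V'$ and $\delta_1$ is small. Hence $\rho_O(y)\ge\delta/(600C_1)$. Take $q'=q$ and
$$
\Phi(z)=z+\kappa\rho_O(z)\,\frac{q-y}{\|q-y\|}.
$$
As $\rho_O$ is $\frac1{200}$-Lipschitz and $\kappa\le\frac12$, the map $\Phi$ sends $V$ into $V$ and satisfies \eqref{e.push}. It fixes $q$, and
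$$
\Phi(y)=y+t(q-y),\qquad\frac{\kappa}{600C_1^2}\le t\le\frac\kappa{200}.
$$

If $r$ is small, the change from the chart at $w$ to the chart at $q$ has almost constant derivative near the $2r$-box, uniformly in $q$. In the chart at $q$, therefore, $\Phi-\mathrm{id}$ is $\vartheta$-Lipschitz, and $\Phi(y)$ equals $(1-t)G(0)$ up to an error of norm at most $t\delta/4$. By (P2) and \eqref{e.offset}, $\Phi(D)$ contains a plaque at $q$ with offset at most
$$
(1-t)\delta+\tfrac38t\delta\le(1-t/2)\delta\le e^{-\eta}\delta .\qedhere
$$
\end{proof}

\section{Proof of the main results}\label{s.proofs}

\subsection{Chain transitive sets: proof of Theorem~\ref{m.local}}
Let $f\in\cR$, and consider the chain transitive subsets of the given set which are not periodic orbits. The intersection of a totally ordered family of such sets is chain transitive. It is not a periodic orbit, since periodic orbits have isolating neighborhoods. By Zorn's lemma there is a minimal element, which we again call $\Lambda$. By Lemma~\ref{l.generate}, it suffices to show that $\Lambda$ generates homoclinic orbits.

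If $\Lambda$ has no periodic orbit, it is an infinite minimal set and Theorem~\ref{m.minimal} applies. If $\Lambda$ contains a cycle without a jump, Lemma~\ref{l.cycle} applies. So we assume that $\Lambda$ contains a periodic orbit $O$ and no cycle without a jump. We make two observations.

\begin{enumerate}[label=(\roman*)]
\item \emph{Let $A$ be a proper closed subset of $\Lambda$. Then every half-orbit in $A$ converges to a periodic orbit, and $A$ contains finitely many periodic orbits.} Indeed, every chain transitive subset of $A$ is a periodic orbit. This applies to limit sets, and to a Hausdorff limit of distinct periodic orbits; the latter is excluded by isolation.

\item \emph{For every periodic orbit $P\subset\Lambda$, there are an orbit in $\Lambda$ converging to $P$ in the past and an orbit in $\Lambda$ converging to $P$ in the future, neither contained in $P$.} To get the first, take $\varepsilon$-chains in $\Lambda$ from $P$ to a point outside a small compact isolating neighborhood. Extend them backwards along $P$, place the first exit at time zero, and let $\varepsilon\to0$. For the second, use chains ending on $P$ and their last time outside the neighborhood.
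\end{enumerate}

We claim that $\Lambda$ is irreducible. Suppose that $f(A)=\Lambda$ for a proper closed subset $A$. Given a periodic orbit $P\subset\Lambda$, take by (ii) a point of $\Lambda\setminus P$ whose forward orbit converges to $P$, and give it a past inside $A$. By (i), this is a connection to $P$ from one of the finitely many periodic orbits in $A$. Repeating the construction produces a cycle without a jump, a contradiction.

By (ii), no periodic point is isolated in $\Lambda$. So $\Lambda$ has a simple point $w$, by Lemma~\ref{l.simple}. Given $\cU$ and $U_0$, apply Proposition~\ref{p.connect} with a ball $V$ disjoint from $O$. Let $W$ be the concentric open ball whose radius is $500$ times smaller. Every jump between two points of $W$ is then $O$-admissible.

Starting from $O$, follow an orbit which leaves it, as in (ii). If this orbit avoids $W$, then by (i) it converges to a periodic orbit in $\Lambda\setminus W$, and we continue from there. There are finitely many such periodic orbits, and none can be repeated. So we eventually obtain an orbit which meets $W$, at a point $x$. In the same way, going backwards from $O$, we obtain $y\in W$ whose forward orbit converges to a periodic orbit in $\Lambda\setminus W$ that equals $O$ or is joined to $O$ by finitely many connections. The point $y$ is not periodic.

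The jump from $x$ to $y$ completes a cycle based at $O$. Lemma~\ref{l.cycle} turns it into an $O$-admissible sequence for some $g\in\cV$, and Proposition~\ref{p.connect}(b) gives a homoclinic orbit. This proves Theorem~\ref{m.local}. \qed

\subsection{Proof of Theorem~\ref{m.palis} and of the corollaries}

\begin{proof}[Proof of Theorem~\ref{m.palis}]
The set $\cH$ is open, because local invariant manifolds depend continuously on the map in the $C^1$ topology. Let $f\in\cS$. For $g$ close to $f$, the set $\CR(g)$ lies in the isolating neighborhoods of the periodic orbits of $f$. It is a union of orbits of $g$, so it consists of their continuations. Thus $\cS$ is open. The two sets are disjoint, since a homoclinic orbit contains non-periodic chain recurrent points.

Let $f\in\cR\setminus\cH$. By Theorem~\ref{m.local}, every chain transitive set is a periodic orbit. There are finitely many periodic orbits, since a Hausdorff limit of distinct ones would be a non-isolated periodic orbit. So $f\in\cS$, and $f$ is Morse--Smale by (G1). As $\cR$ is dense, the theorem follows.
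\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc.entropy}]
Maps in $\cS$ have finitely many periodic points, and zero entropy by the variational principle. Maps in $\cH$ have infinitely many periodic points and positive entropy. This proves the first assertion. The interior of the set of zero entropy maps contains $\cS$ and is disjoint from $\cH$, so the second follows from Theorem~\ref{m.palis}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc.homology}]
Homotopy classes are open in $\End$. If a class meets the open set $\cS$, it contains a $C^\infty$ map with zero entropy. By Yomdin's theorem~\cite{Yo}, the entropy of a $C^\infty$ map is at least the logarithm of the spectral radius of its action on homology. So the given class does not meet $\cS$, and Theorem~\ref{m.palis} shows that $\cH$ is open and dense in it.
\end{proof}

\appendix
\section{On Pugh's linear lemma}

Here we prove Lemma~\ref{l.pugh}. The decomposition into subspaces with comparable rates is that of Pugh and Robinson~\cite{PR}, written in the dual space.

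On $X=T_w^*M$, consider the Euclidean norms $|\xi|_k=|\xi\circ T_k^{-1}|$. Divide each by its maximum on the unit sphere, and pass to a subsequence converging to a non-zero seminorm. Choose a complement of its kernel, and repeat the procedure on the kernel. We obtain a decomposition $X=X_1\oplus\dots\oplus X_r$, a constant $C\ge1$ and positive numbers $s_{k,i}$ such that, for $k$ in a subsequence,
$$
C^{-1}s_{k,i}|\xi|\le|\xi|_k\le s_{k,i}|\xi|\quad(\xi\in X_i),\qquad s_{k,i}/s_{k,i+1}\to0 .
$$

For $v\in T_wM=X^*$, let $v^i$ be its restriction to $X_i$. Then $|v^i|\le s_{k,i}|T_kv|$. Conversely, extend $u\in X_i^*$ by zero on the $|\cdot|_k$-orthogonal complement of $X_i$. This gives a vector $R_{k,i}u$, linear in $u$, with
$$
(R_{k,i}u)^i=u,\qquad|T_kR_{k,i}u|\le C|u|/s_{k,i}.
$$

Fix an integer $n>2C/\eta$ and put $\gamma=1/(3Cr)$. We choose, in the order $\ell_1,J_1,\ell_2,J_2,\dots$, positive numbers $\ell_i$ and disjoint sets $J_i$ of $n$ indices from the subsequence, such that
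$$
s_{k,j}/\ell_j\le\gamma\,s_{k,i}/\ell_i\qquad(k\in J_i,\ j\ne i).
$$
For $j<i$ this holds if the indices in $J_i$ are large. For $j>i$ it holds if $\ell_j$ is large. Define $\|v\|=\max_i|v^i|/\ell_i$. Then $m_k\ge\ell_i/s_{k,i}$ for $k\in J_i$.

Let $N$ exceed all the chosen indices. Put $Q'_kv=\frac1nR_{k,i}v^i$ for $k\in J_i$, and $Q'_k=0$ for the other $k<N$. For $k\in J_i$ and $j\ne i$ we have
$$
|T_kQ_k'v|\le\tfrac Cn\,m_k\|v\|,\qquad(Q_k'v)^i=\tfrac1nv^i,\qquad|(Q'_kv)^j|/\ell_j\le\tfrac{C\gamma}n\|v\|.
$$
So the partial sums of the $Q_k'$ have norm at most $1+Cr\gamma=4/3$, and their total sum $S$ satisfies $\|S-I\|\le1/3$. Hence $\|S^{-1}\|\le3/2$, and the maps $Q_k=Q_k'S^{-1}$ have the required properties. \qed

\end{document}
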